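\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\title[Gas dynamics with radial symmetry]{Gas dynamics with radial symmetry:\\ only steady states are globally regular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}[section]

\def\R{\mathbb{R}}
\def\pa{\partial}
\def\bu{\mathbf{u}}
\def\x{\mathbf{x}}
\def\grad{\nabla}
\def\div{\grad\cdot}
\def\cE{\mathcal{E}}
\def\cQ{\mathcal{Q}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\Ew{E_{\mathrm w}}
\def\eps{\varepsilon}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We determine which radially symmetric $H^s$ perturbations of a gas at
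rest generate global smooth solutions of the compressible Euler
equations in two and three dimensions. The entropy may vary, and in two
dimensions the flow may swirl. We show that the solution is global
\emph{if and only if} it is steady. All other data blow up in finite
time, with no assumption on their size, sign or support. The proof
follows a pair of weighted Riemann invariants. The energy flux through a
characteristic shows that a global solution sends no sound to infinity.
A rigidity argument of Rellich type then shows that such a solution does
not depend on time.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}\label{sec:intro}
We consider the compressible Euler equations for a polytropic gas in $\R^n$,
\begin{align}
&\pa_t\rho+\div(\rho\bu)=0,\label{eq:density}\\
&\pa_t(\rho\bu)+\div(\rho\bu\otimes\bu)+\grad p=0,\label{eq:momentum}\\
&\pa_tp+\bu\cdot\grad p+\gamma p\,\div\bu=0,\label{eq:pressure}
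\end{align}
with initial data $(\rho_0,\bu_0,p_0)$. The unknowns are the density
$\rho>0$, the velocity $\bu$ and the pressure $p>0$, and $\gamma>1$ is a
constant. The flow is called isentropic if $p\rho^{-\gamma}$ is
constant. At spatial infinity the gas is at rest, and we choose units in
which this state is
\[(\rho,\bu,p)=(1,0,p_*),\qquad p_*:=1/\gamma.\]
Its sound speed is $1$.

The system is locally wellposed for $H^s$ perturbations of the rest
state. The basic global question is
\begin{center}
\emph{Exactly which initial data lead to a solution that is smooth for all time?}
\end{center}
For pressure-less flows with radial symmetry, Tan \cite{Tan} answered
the corresponding question for the Euler-Poisson equations by a sharp
critical threshold, and found subcritical and supercritical regions for
the Euler-alignment equations. The first two problems left open in
\cite[Section 5]{Tan} concern radial flows with pressure and radial
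flows with swirl. We treat both effects for
\eqref{eq:density}-\eqref{eq:pressure}.

\subsection{The one-dimensional theory}
For isentropic flows in 1D, the answer is known. A solution is global if
and only if both Riemann invariants are initially non-decreasing. This
goes back to Lax \cite{Lax}, and was completed for large data by Chen,
Pan and Zhu \cite{CPZ}. In particular, every non-constant $H^s$
perturbation of the rest state blows up.

With variable entropy, the two families of waves exchange amplitude, and
a compression can turn into a rarefaction. The blowup criterion in
\cite{CPZ} then requires a sufficiently strong compression. Temple and
Young \cite{TY} showed that a non-constant entropy can even sustain
shock-free solutions that are periodic in space and time.

\subsection{Singularity formation in multi-dimensions}
For $n\geq2$, the geometry couples the two families as well, and waves
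lose amplitude as they spread. The known blowup results are mainly of
three types.

The first type uses averaged quantities. Sideris \cite{Sideris} proved
blowup in 3D for compactly supported perturbations that have a large
outward momentum, or satisfy a positivity condition near the edge of
their support. See \cite{Rammaha} for 2D, and \cite{LW} for a version of
the argument for radial data without compact support. Each of these
results needs an inequality on the data.

The second type concerns small, compactly supported data. After the work
of John \cite{John} on radial quasilinear waves, the lifespan was
analyzed by Alinhac \cite{Alinhac} for 2D radial flows with swirl, and
by Godin \cite{Godin1} for 3D radial flows with variable entropy.
Without symmetry, shock formation was described by Christodoulou and
Miao \cite{CM}. Recently, Klainerman, Wang, Yang and Yu \cite{KWYY}
proved that all sufficiently small, non-trivial, compactly supported
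irrotational perturbations blow up in 3D.

The third type concerns special classes of large radial data. These
include supersonic expanding waves with a strong compression
\cite{CCW,CEHS,CEH}, and imploding solutions \cite{MRRS}.

\subsection{Global smooth solutions}
There are also non-steady global solutions. Some describe a gas that
expands into vacuum \cite{Grassin}, or a supersonic rarefaction
\cite{CEHS}. Others stay close to the rest state in 3D. They were
constructed by Yu \cite{Yu} from data that are not localized, and in
spherical symmetry by Abbrescia, Speck and Yu \cite{ASY}. For $n\geq4$,
all small, smooth, compactly supported perturbations that are isentropic
and irrotational are global \cite{Klainerman}.
\medskip

These results do not decide the fate of a general radial datum in $H^s$.
It may have no front, and its waves may cross the origin with large
amplitude.

In this paper, we give a complete answer for $n=2$ and $n=3$: \emph{a
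radially symmetric $H^s$ solution is global if and only if it is
steady}. The precise statement is Theorem~\ref{thm:main}. Our argument
does not follow the gradient of the solution up to the singularity. It
uses only undifferentiated quantities and their balance laws.

Section \ref{sec:radial} introduces a pair of wave amplitudes and states
the main result. Section \ref{sec:far} shows that a global solution has
no outgoing radiation. Section \ref{sec:rigid} shows that it is
therefore steady. Some open problems are listed in section
\ref{sec:discussion}.

\section{Radially symmetric solutions and the wave amplitudes}\label{sec:radial}
Throughout the paper,
\[n\in\{2,3\},\qquad \nu:=\frac{n-1}{2}\in\Big\{\frac12,\,1\Big\}.\]
A flow is radially symmetric if, with $r=|\x|$,
\begin{equation}\label{eq:radial}
\rho=\rho(r,t),\quad p=p(r,t),\quad
\bu=\frac{\x}{r}\,u(r,t)+\frac{\x^\perp}{r}\,v(r,t).
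\end{equation}
The swirl $v$ is present only for $n=2$. For $n=3$ we set $v\equiv0$.
We use the standard local theory.

\begin{theorem}[Local wellposedness \cite{Kato2,Majda}]\label{thm:local}
Suppose
\begin{equation}\label{eq:data}
\rho_0>0,\quad p_0>0,\quad (\rho_0-1,\bu_0,p_0-p_*)\in H^s(\R^n),\quad s>\frac n2+1.
\end{equation}
Then \eqref{eq:density}-\eqref{eq:pressure} has a unique solution on a
maximal interval $[0,T_*)$, with $\rho,p>0$ and
\[(\rho-1,\bu,p-p_*)\in C([0,T_*),H^s)\cap C^1([0,T_*),H^{s-1}).\]
If $T_*<\infty$, then
\begin{equation}\label{eq:BKM}
\int_0^{T_*}\|\grad(\rho,\bu,p)(\cdot,t)\|_{L^\infty}\,dt=\infty.
\end{equation}
\end{theorem}

The solution is $C^1$, and it keeps the form \eqref{eq:radial} by
uniqueness. Radial $H^1$ functions satisfy
$r^{n-1}f(r)^2\leq2\int_r^\infty|ff'|\,r'^{\,n-1}dr'$. Hence
\begin{equation}\label{eq:decay}
r^\nu\big(|\rho-1|+|u|+|v|+|p-p_*|\big)\to0\quad\text{as }r\to\infty,
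\end{equation}
uniformly on compact subintervals of $[0,T_*)$.

\subsection{The Lagrangian formulation}
Let $J=J(p):=(\gamma p)^{-1/\gamma}$. By \eqref{eq:pressure}, $1/J$
satisfies the same continuity equation as $\rho$. So
\[m=\frac{a^n}{n}:=\int_0^r\frac{r'^{\,n-1}}{J(p(r',t))}\,dr'\]
is constant along particle paths. We use $m$, or equivalently $a$, as the
particle label, with $\pa_a=a^{n-1}\pa_m$. From now on $\pa_t$ is taken
at a fixed label, and $r=r(a,t)$ is the position of the particle.

The entropy and the angular momentum are transported, so
\[\mu:=\rho J\quad\text{and}\quad h:=\tfrac14\mu r^2v^2\]
depend only on the label. With $y:=r^n/n$, the Euler equations become
\begin{equation}\label{eq:lag}
y_m=J,\qquad y_t=r^{n-1}u,\qquad \mu r^{1-n}u_t+p_m=\frac{h}{y^2},
\qquad y|_{m=0}=0.
\end{equation}
At $t=0$, both $r/a$ and $r_a$ are bounded above and below by positive
constants. The same is true of $\mu$, and $\mu_a$ is bounded. From
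\eqref{eq:data} and \eqref{eq:decay} we get
\begin{equation}\label{eq:muh}
\lim_{a\to\infty}\mu=1,\quad\int_1^\infty a\mu_a^2\,da<\infty,\quad
0\leq h\leq C(1+a),\quad\int_1^\infty\frac hm\,dm<\infty.
\end{equation}
Here and below, constants may depend on $\gamma$ and on the initial
data, but not on $a$ or $t$.

Define
\begin{equation}\label{eq:e}
e(J):=\frac{pJ-p_*}{\gamma-1}+p_*(J-1).
\end{equation}
Then $e(1)=0$ and $e'(J)=p_*-p$. So $e$ is convex, and
$e(J)\geq c\min\{|J-1|,|J-1|^2\}$. By \eqref{eq:lag},
\[\pa_t\Big(\frac{\mu u^2}{2}+\frac hy+e(J)\Big)+\pa_m\big(r^{n-1}u(p-p_*)\big)=0.\]
Together with \eqref{eq:decay}, this shows that the energy
\begin{equation}\label{eq:energy}
E:=\int_0^\infty\Big(\frac{\mu u^2}{2}+\frac hy+e(J)\Big)\,dm<\infty
\end{equation}
is conserved. It controls the displacement $\xi:=y-m=\int_0^m(J-1)\,dm'$
uniformly in time. Indeed, $|\xi|\leq C(\sqrt{mE}+E)$, so for large $a$,
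\begin{equation}\label{eq:xi}
|\xi|\leq Ca^{n/2},\qquad \theta:=(r/a)^{n-1}=1+O(a^{-1}).
\end{equation}

\subsection{Steady states and the balanced pressure}
A solution of \eqref{eq:lag} with $u\equiv0$ is a solution of the ODE system
\begin{equation}\label{eq:steady}
\bar y_m=J(\bar p),\qquad \bar p_m=h/\bar y^2.
\end{equation}
When there is swirl, $p-p_*$ does not measure the strength of a sound
wave. We subtract instead the pressure that a particle would have if all
the gas outside it were in equilibrium.

\begin{lemma}[Balanced pressure]\label{lem:P}
For $M$ large, there is a $C^1$ function $P(m,y)$ on
$\{m>M,\ |y-m|<m/4\}$ such that
\begin{equation}\label{eq:P}
P_m+J(P)P_y=\frac{h}{y^2},\qquad |P-p_*|\leq\frac Cm,\qquad|P_y|\leq\frac{C}{m^2}.
\end{equation}
A solution of \eqref{eq:steady} that starts on the graph
$\bar p=P(m,\bar y)$ exists and stays on it for all larger $m$. If
$n=3$, then $P\equiv p_*$.
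\end{lemma}
\begin{proof}
Fix $\eps>0$ such that $|J(p)-1|\leq\frac14$ for $|p-p_*|\leq\eps$. Take
$(m_0,y_0)$ in the domain. For a continuous $\bar p$ on $[m_0,\infty)$
with $|\bar p-p_*|\leq\eps$, set
\[\bar y(m)=y_0+\int_{m_0}^mJ(\bar p)\,dm',\qquad
\mathcal T\bar p(m)=p_*-\int_m^\infty\frac{h}{\bar y^2}\,dm'.\]
Then $|\bar y-m|<m/4$, and \eqref{eq:muh} gives
$|\mathcal T\bar p-p_*|\leq C/m$. In the supremum norm, $\mathcal T$ is
$C^1$ in $(\bar p,y_0)$, with derivatives bounded by $C/m_0$ and
$C/m_0^2$ respectively. For $M$ large it has a unique fixed point, which
is $C^1$ in $y_0$. Put $P(m_0,y_0)=\bar p(m_0)$. The two bounds in
\eqref{eq:P} follow.

By uniqueness of the fixed point, $\bar p(m)=P(m,\bar y(m))$ for
$m\geq m_0$, and also on a short continuation of $(\bar y,\bar p)$ to
the left. So the graph of $P$ is locally swept out by the flow of
\eqref{eq:steady} from a $C^1$ curve. Hence $P$ is $C^1$, and it
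satisfies the equation in \eqref{eq:P}.
\end{proof}

By \eqref{eq:xi}, $|y-m|\leq m/8$ for all large $a$ and all $t$. There we
evaluate $P$ at $(m,y(m,t))$, and write
\[q:=p-P,\qquad\sigma:=J(p)-J(P),\qquad k(p):=\sqrt{-J'(p)},\]
\[U:=\sqrt\mu\,u,\qquad \zeta:=\int_P^pk(p')\,dp',\qquad\omega:=r^\nu\mu^{-1/4}.\]
Note that $k(p_*)=1$ and $J''(p_*)=\gamma+1$. The quantities that we
follow are
\begin{equation}\label{eq:pair}
(W,Z):=\Big(\frac\omega2(U+\zeta),\ \frac\omega2(U-\zeta)\Big).
\end{equation}
They are the amplitudes of the outgoing and the incoming wave. Both
vanish on a steady flow. The weight $\omega$ compensates for geometric
spreading and for the varying entropy.

\subsection{Main results}

\begin{theorem}[Sharp threshold condition]\label{thm:main}
Let $n\in\{2,3\}$ and $\gamma>1$. Consider the Euler equations
\eqref{eq:density}-\eqref{eq:pressure} with initial data that satisfy
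\eqref{eq:data} and the radial symmetry \eqref{eq:radial}.
\begin{itemize}
\item (Subcritical region) If
\begin{equation}\label{eq:threshold}
u_0(r)=0\quad\text{and}\quad\pa_rp_0(r)=\frac{\rho_0(r)v_0(r)^2}{r}
\end{equation}
for all $r>0$, then the solution is steady, and $T_*=\infty$.
\item (Supercritical region) If \eqref{eq:threshold} fails at some
$r>0$, then $T_*<\infty$, and the solution blows up in the sense of
\eqref{eq:BKM}.
\end{itemize}
\end{theorem}

Without swirl, \eqref{eq:threshold} says that $\bu_0\equiv0$ and
$p_0\equiv p_*$. We obtain the radial counterpart of the 1D statement
recalled in the introduction.

\begin{corollary}
For an isentropic gas in two or three dimensions, every non-constant,
radially symmetric datum without swirl that satisfies \eqref{eq:data}
blows up in finite time.
\end{corollary}

\begin{remark}
Unlike \cite{Alinhac,Godin1,CM,KWYY}, Theorem \ref{thm:main} needs
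neither smallness nor compact support. On the other hand, \cite{CM,KWYY}
need no symmetry. Unlike \cite{Sideris,Rammaha,LW,CCW,CEHS,CEH}, it needs
no sign condition and no lower bound on the compression. In 2D, it shows
that a steady radial vortex of any strength loses regularity under every
radial $H^s$ perturbation that is not itself steady.
\end{remark}

\begin{remark}
The conclusion fails for $n\geq4$ \cite{Klainerman}. It fails in 3D for
the Chaplygin gas \cite{Godin2}, where $J''=0$. It also fails in 3D if no
decay such as \eqref{eq:data} is imposed \cite{ASY}. The dimension, the
condition $J''\neq0$ and the finite energy all enter in
Lemma~\ref{lem:limit}.
\end{remark}

\begin{remark}
We first show that the solution does not radiate, and then that it is
stationary. This division is borrowed from the channels of energy method
of Duyckaerts, Kenig and Merle \cite{DKM} for semilinear waves.
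Proposition \ref{prop:rellich} is a nonlinear, time-averaged version of
the theorems of Rellich \cite{Rellich} and Kato \cite{Kato1} on the
absence of embedded eigenvalues. The multiplier in Proposition
\ref{prop:total} is of Morawetz type \cite{Morawetz}.
\end{remark}

\section{Absence of outgoing waves}\label{sec:far}
In this section and the next, we assume that $T_*=\infty$. Our first
goal is the following estimate.

\begin{theorem}[No radiation]\label{thm:norad}
There is $a_0$ such that, for all $a\geq a_0$ and $t\geq0$,
\begin{equation}\label{eq:norad}
|W(a,t)|\leq\min\{1,Ca^{-1/2}\},\qquad|Z(a,t)|\leq1.
\end{equation}
Moreover, $\sup_{t\geq0}|Z(a,t)|\to0$ as $a\to\infty$.
\end{theorem}

\begin{definition}
A point $(a,t)$ is \emph{small} if $a\geq a_0$ and $|W|,|Z|\leq1$ there.
We write $o(1)$ for a quantity that is bounded, at small points, by a
function of $a$ alone that tends to zero as $a\to\infty$. We write
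$o(X)$ for $o(1)X$.
\end{definition}

The large number $a_0$ will be fixed after Lemma \ref{lem:arc}.
Increasing it does not affect the constants below.

\subsection{The dynamics of the pair}
Write $k=k(p)$, and let $\lambda:=\theta/(k\sqrt\mu)$ be the sound speed
in the variable $a$. At small points, $|u|+|q|\leq Ca^{-\nu}$, and
\begin{equation}\label{eq:lin}
\begin{gathered}
a^\nu u=(1+o(1))(W+Z),\qquad a^\nu q=(1+o(1))(W-Z),\\
\sigma=-(1+o(1))q,\qquad\lambda=1+o(1)\in[\tfrac12,2].
\end{gathered}
\end{equation}
From \eqref{eq:lag} and \eqref{eq:P},
\begin{equation}\label{eq:uq}
\mu\theta^{-1}u_t+q_a=-a^{n-1}P_y\sigma,\qquad
J_t=\theta\Big(u_a+2\nu\frac{r_a}{r}u\Big),\qquad r_a=\frac J\theta.
\end{equation}
Let $\pa_aP$ and $\pa_tP$ denote derivatives of the composed function
$P(m,y(m,t))$. They vanish if $n=3$. If $n=2$, then \eqref{eq:muh} and
\eqref{eq:P} give $a^{n-1}P_y=O(a^{-3})$, and at small points
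\begin{equation}\label{eq:dP}
\pa_aP=a^{n-1}\Big(\frac h{y^2}+\sigma P_y\Big)=O(a^{-2}),\qquad
\pa_tP=r^{n-1}uP_y=O(a^{-3}|u|).
\end{equation}
We will also use the following consequences of \eqref{eq:lag} and \eqref{eq:uq}:
\begin{equation}\label{eq:xieq}
\begin{gathered}
\xi_t=a^{n-1}\theta u,\qquad \xi_a=-(1+o(1))a^{n-1}q+O(a^{-1}),\\
(\mu\theta^{-1}u)_t+q_a=O\big(a^{-1}u^2+a^{-3}|q|\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:transport}
Let $\beta:=a^{-1}+|\mu_a|$. At small points,
\[|W_t+\lambda W_a|\leq C\beta|Z|+Ca^{-3/2}|W|,\qquad
|Z_t-\lambda Z_a|\leq C\beta|W|+Ca^{-3/2}|Z|.\]
\end{lemma}
\begin{proof}
By \eqref{eq:dP}, $\zeta_a=kq_a+O(a^{-2}|q|)$ and
$\zeta_t=-J_t/k+O(a^{-3}|u|)$. So \eqref{eq:uq} reads
\[U_t+\lambda\zeta_a=O(a^{-2}|q|),\qquad
\zeta_t+\lambda U_a=-2\lambda\frac{\omega_a}{\omega}U+O(a^{-3}|u|).\]
Since $\omega_t/\omega=\nu u/r$, we obtain, up to errors $O(a^{-2})(|W|+|Z|)$,
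\[W_t+\lambda W_a=-\lambda\frac{\omega_a}{\omega}Z+\frac{\nu u}{r}W,\qquad
Z_t-\lambda Z_a=\lambda\frac{\omega_a}{\omega}W+\frac{\nu u}{r}Z.\]
Finally, $|\omega_a/\omega|\leq C\beta$ and $|u|/r\leq Ca^{-3/2}$.
\end{proof}

\subsection{Balance laws}
Define the wave energy and its flux by
\[\cE:=a^{n-1}\Big(\frac{U^2}{2}+\int_P^p(p'-P)k(p')^2\,dp'\Big),\qquad
\cQ:=r^{n-1}qu.\]
Define the wave momentum and its flux by
\[\cM:=-\exp(g)\,a^{n-1}\mu\theta^{-1}\sigma u,\qquad
\cN:=\exp(g)\,a^{n-1}\Big(\frac{U^2}2+H\Big),\]
where
\[H:=\int_P^p(p-p')k(p')^2\,dp'\geq0,\qquad
g(a):=\frac1a\int_0^a a'\,\frac{|\mu_a(a')|}{\mu(a')}\,da'.\]
These are adaptations of two classical entropy pairs of the $p$-system.
The factor $\exp(g)$ will absorb the entropy gradient. By \eqref{eq:muh}
and the Cauchy-Schwarz inequality, $g=o(1)$. So at small points
\begin{equation}\label{eq:quad}
\cE,\ \cN=(1+o(1))(W^2+Z^2),\qquad\cQ,\ \cM=W^2-Z^2+o(\cE).
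\end{equation}
We also have $\cE\leq Ca^{n-1}(u^2+e(J)+|P-p_*|^2)$ there. Hence, by
\eqref{eq:energy} and \eqref{eq:P}, there is a constant $C_0$ such that
\begin{equation}\label{eq:C0}
\int_R^\infty\cE(a,t)\,da\leq C_0\quad
\text{whenever $(a,t)$ is small for all $a\geq R$.}
\end{equation}

\begin{lemma}\label{lem:balance}
At small points,
\begin{align}
\cE_t+\cQ_a&=0,\label{eq:B1}\\
\cM_t+\cN_a&\geq-\frac{4\nu WZ+o(\cE)}{a},\label{eq:B2}\\
(\mu\theta^{-1}\xi u)_t+(\xi q)_a&=4WZ+o(\cE)+O(a^{-5/2}).\label{eq:B3}
\end{align}
\end{lemma}
\begin{proof}
The integral in $\cE$ has time derivative $-qJ_t+\sigma\pa_tP$. So by \eqref{eq:uq},
\[\cE_t=-r^{n-1}u\,(q_a+a^{n-1}P_y\sigma)-q(r^{n-1}u)_a+a^{n-1}\sigma r^{n-1}uP_y=-\cQ_a.\]

Next, we have
$H_a=-\sigma q_a-(\sigma+k(P)^2q)\pa_aP=-\sigma q_a+O(a^{-2}q^2)$. We
also have $\sigma_t=J_t+O(a^{-3}|u|)$ and $\theta_t=2\nu\theta u/r$.
Together with \eqref{eq:uq}, this gives
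\[(-\mu\theta^{-1}\sigma u)_t+\Big(\frac{U^2}{2}+H\Big)_a
=\frac{\mu_a}{\mu}\frac{U^2}{2}-2\nu\frac{J(P)}{\theta r}U^2+O(a^{-2})(u^2+q^2).\]
Multiply by $\exp(g)a^{n-1}$. Since $g_a=|\mu_a|/\mu-g/a$ and $H\geq0$,
the terms that contain $\mu_a$ have a non-negative sum. Thus
\[\cM_t+\cN_a\geq\frac{\nu a^{n-1}(q^2-u^2)+o(\cE)}{a}.\]
This is \eqref{eq:B2}, because $a^{n-1}(u^2-q^2)=4WZ+o(\cE)$.

Finally, by \eqref{eq:xieq} and \eqref{eq:xi}, the left hand side of
\eqref{eq:B3} equals $a^{n-1}(u^2-q^2)+o(\cE)+O(|q|/a)$. The last error
satisfies
$|q|/a\leq Ca^{-3/2}\cE^{1/2}\leq C(a^{-1/2}\cE+a^{-5/2})$.
\end{proof}

The next lemma is where the nonlinearity is used. For linear sound, only
the incoming wave carries energy across an outgoing characteristic. Here
there is also a cubic contribution from the outgoing wave.

\begin{lemma}[Fluxes through characteristics]\label{lem:flux}
Let $\kappa:=(\gamma+1)/6$. At small points,
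\begin{align}
\lambda\cE-\cQ&=2Z^2+\kappa a^{-\nu}W^3+o\big(Z^2+a^{-\nu}|W|^3\big),\label{eq:F1}\\
\cN-\lambda\cM&=2Z^2-\kappa a^{-\nu}W^3+o\big(Z^2+a^{-\nu}|W|^3\big),\label{eq:F2}\\
\lambda\cE+\cQ&=2W^2-\kappa a^{-\nu}Z^3+o\big(W^2+a^{-\nu}|Z|^3\big).\label{eq:F3}
\end{align}
\end{lemma}
\begin{proof}
Completing squares, we find
\begin{align*}
\lambda\cE\mp\cQ&=\lambda a^{n-1}\Big[\frac12(U\mp kq)^2+\int_P^p(p'-P)\big(k(p')^2-k^2\big)\,dp'\Big],\\
\cN-\lambda\cM&=\exp(g)\,a^{n-1}\Big[\frac12\Big(U+\frac\sigma k\Big)^2+H-\frac{\sigma^2}{2k^2}\Big].
\end{align*}
For $p'$ between $P$ and $p$, we have
$k(p')^2=k^2+(6\kappa+o(1))(p-p')$. So the integral above equals
$(\kappa+o(1))q^3$. Likewise,
\[H=\tfrac12k^2q^2+(2\kappa+o(1))q^3,\qquad-\sigma=k^2q+(3\kappa+o(1))q^2,\]
and therefore $H-\sigma^2/(2k^2)=-(\kappa+o(1))q^3$.

Both $kq$ and $-\sigma/k$ equal $\zeta+O(q^2)$. Hence $a^\nu(U-kq)$ and
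$a^\nu(U+\sigma/k)$ are both of the form $(2+o(1))Z+O(a^{-\nu}W^2)$.
Moreover,
\[a^{n-1}q^3=(1+o(1))a^{-\nu}\big(W^3+O(W^2|Z|+Z^2)\big).\]
Since $a^{-\nu}W^2|Z|\leq a^{-\nu/2}(Z^2+a^{-\nu}|W|^3)$, we get
\eqref{eq:F1} and \eqref{eq:F2}. Replacing $u$ by $-u$ changes $(W,Z)$
into $(-Z,-W)$, and turns \eqref{eq:F1} into \eqref{eq:F3}.
\end{proof}

\subsection{Uniform boundedness of $(W,Z)$}
A curve $a=\chi(t)$ is an outgoing characteristic if $\chi'=\lambda$,
and an incoming one if $\chi'=-\lambda$. The function $\lambda$ is
positive and $C^1$, and it is bounded on $a\geq a_0$ for bounded times.
So these curves do not escape to infinity in finite time, and curves of
the same family do not cross. We call an arc of a characteristic
\emph{admissible} if $(a,t)$ is small whenever $t$ belongs to its time
interval and $a\geq\chi(t)$.

By \eqref{eq:decay} and \eqref{eq:P},
\begin{equation}\label{eq:WZinf}
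W,Z\to0\quad\text{as $a\to\infty$, uniformly for bounded $t$.}
\end{equation}
In particular, the fluxes in \eqref{eq:B1} and \eqref{eq:B2} vanish at $a=\infty$.

\begin{lemma}\label{lem:arc}
Consider an admissible arc that lies in $a\geq R\geq a_0$. Let $V=W$ if
it is outgoing, and $V=Z$ if it is incoming. Let $\eta$ be the supremum
of $\int_{\chi(t)}^\infty\cE\,da$ along the arc. Then, on the arc,
\begin{equation}\label{eq:osc}
\sup V-\inf V\leq C_1\Big(R^{-1/2}\eta^{1/2}+R^{-1/4}\sup|V|\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let the arc be outgoing. By \eqref{eq:B1},
\begin{equation}\label{eq:Eflux}
\frac{d}{dt}\int_{\chi(t)}^\infty\cE\,da=-(\lambda\cE-\cQ)\big|_{a=\chi(t)}.
\end{equation}
Take the piece of the arc where $R'\leq a\leq2R'$. It lasts for a time at
most $2R'$. On this piece, \eqref{eq:Eflux}, \eqref{eq:F1} and
\eqref{eq:muh} give
\[\int Z^2\,dt\leq\eta+C\int a^{-\nu}|W|^3\,dt\leq\eta+CR'^{\,1/2}\sup W^2,
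\qquad\int\beta^2\,dt\leq\frac{C}{R'}.\]
By Lemma \ref{lem:transport} and the Cauchy-Schwarz inequality, the
variation of $W$ on the piece is at most
$CR'^{\,-1/2}\eta^{1/2}+CR'^{\,-1/4}\sup|W|$. Now sum over $R'=2^jR$,
$j\geq0$. For an incoming arc, use \eqref{eq:F3} in place of \eqref{eq:F1}.
\end{proof}

We now fix $a_0$ so large that, in addition,
\begin{equation}\label{eq:a0}
C_1a_0^{-1/4}\leq\tfrac18,\qquad C_1C_0^{1/2}a_0^{-1/2}\leq\tfrac18,\qquad
|W(a,0)|,|Z(a,0)|\leq\tfrac14\ \text{ for }a\geq a_0.
\end{equation}
Then the oscillation in \eqref{eq:osc} is at most $\frac14$ on every
admissible arc.

For $t_0\geq0$, let $\Omega(t_0)$ be the union of the strip
$\{a\geq a_0,\ 0\leq t\leq t_0\}$ and the closed region to the right of
the outgoing characteristic that starts from $(a_0,t_0)$.

\begin{lemma}\label{lem:small}
If $|W(a_0,t)|\leq\frac12$ for $0\leq t\leq t_0$, then every point of
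$\Omega(t_0)$ is small.
\end{lemma}
\begin{proof}
Suppose that all points of $\Omega(t_0)$ with $t\leq T$ are small. This
is true for $T=0$. Follow the two characteristics backward from such a
point. The incoming one stays in $\Omega(t_0)$ until $t=0$. The outgoing
one stays there until it reaches either $t=0$, or $a=a_0$ at a time
$t\leq t_0$. Both arcs are admissible. Hence $|Z|\leq\frac12$ and
$|W|\leq\frac34$ at the given point. By \eqref{eq:WZinf} and continuity,
the bounds $|W|,|Z|\leq1$ persist beyond $T$, and therefore for all time.
\end{proof}

In particular, $\Omega(0)$ consists of small points. It follows that
energy does not travel faster than sound: for every $\delta>0$,
\begin{equation}\label{eq:speed}
\lim_{T\to\infty}\ \sup_{0\leq t\leq T}\int_{(1+\delta)T}^\infty\cE(a,t)\,da=0.
\end{equation}
Indeed, let $L=\delta T/2$ with $T$ large. At small points with
$a\geq L$, we have $\lambda<1+\frac\delta2$ and
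$|\cQ|\leq(1+\frac\delta2)\cE$. So the line $a=L+(1+\frac\delta2)t$ stays
in $\Omega(0)$, and the wave energy to its right does not increase. This
energy is thus at most $\int_L^\infty\cE(a,0)\,da$, which tends to zero.

\subsection{Asymptotic behavior along outgoing characteristics}

\begin{lemma}\label{lem:limit}
On an admissible outgoing arc that extends to $t=\infty$, we have $W\to0$.
\end{lemma}
\begin{proof}
By \eqref{eq:lin}, $\chi(t)/t\to1$. By Lemma \ref{lem:arc}, $W$ has a
limit $W_\infty$ along the arc. Since $\nu\leq1$,
\[\Theta(T):=\int_1^Tt^{-\nu}\,dt\geq\ln T\to\infty.\]
All integrals along the arc will start from a fixed large time. Its
choice changes them only by a constant.

\textit{Step 1: the energy flux.} The integral in \eqref{eq:Eflux} stays
between $0$ and $C_0$. So the time integral of $\lambda\cE-\cQ$ along
the arc is bounded above and below. By \eqref{eq:F1},
\begin{equation}\label{eq:step1}
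\kappa|W_\infty|^3\leq3\limsup_{T\to\infty}\frac1{\Theta(T)}\int^TZ(\chi(t),t)^2\,dt.
\end{equation}

\textit{Step 2: the incoming wave is too weak.} Subtract \eqref{eq:B2}
from \eqref{eq:B1}:
\[(\cE-\cM)_t+(\cQ-\cN)_a\leq\frac{4\nu WZ+o(\cE)}{a}.\]
Here $\cE-\cM=2Z^2+o(\cE)$ and $\cQ-\cN=-2Z^2+o(\cE)$. Fix
$\delta\in(0,\frac12)$. Let $\varphi$ be equal to $1$ on $[0,1-\delta]$,
equal to $2$ on $[1+\delta,\infty)$, and linear in between. Multiply the
inequality by $\varphi(a/t)$ and integrate over $a>\chi(t)$. We get
\begin{equation}\label{eq:weighted}
\frac{d}{dt}\int_{\chi(t)}^\infty\varphi\,(\cE-\cM)\,da
+\varphi\,\big(\lambda\cE-\cQ+\cN-\lambda\cM\big)\big|_{a=\chi(t)}
\leq\int_{\chi(t)}^\infty S\,da,
\end{equation}
where
\[S=\frac{\varphi'}{t}\Big(\cQ-\cN-\frac at(\cE-\cM)\Big)+\varphi\,\frac{4\nu WZ+o(\cE)}{a}.\]

For large $t$, we have $\chi(t)>(1-\delta)t$. Where
$\chi(t)<a<(1+\delta)t$,
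\[tS\leq-\frac{Z^2}{\delta}+C|WZ|+\frac{o(\cE)}{\delta}\leq C\delta\,\cE,\]
if $t$ is large depending on $\delta$. Where $a>(1+\delta)t$, we have
$tS\leq C\cE$, and \eqref{eq:speed} applies. So the right hand side of
\eqref{eq:weighted} is at most $C\delta/t$ for large $t$, with $C$
independent of $\delta$.

In the boundary term of \eqref{eq:weighted}, the cubic terms of
\eqref{eq:F1} and \eqref{eq:F2} cancel. This term is therefore at least
$3Z^2-\delta t^{-\nu}$ for large $t$. The first integral in
\eqref{eq:weighted} is bounded. Integrating in time, we see that the
right hand side of \eqref{eq:step1} is at most $C\delta$. Since $\delta$
is arbitrary, $W_\infty=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norad}]
Suppose $|W(a_0,t)|\leq\frac12$ on $[0,t_0]$. This holds for $t_0=0$.
The forward outgoing characteristic from a point $(a,t)\in\Omega(t_0)$
stays in $\Omega(t_0)$. By Lemma \ref{lem:small} it is admissible, and by
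Lemma \ref{lem:limit}, $W\to0$ along it. Then \eqref{eq:osc} and
\eqref{eq:a0} give
\[|W(a,t)|\leq\tfrac87C_1C_0^{1/2}a^{-1/2}\leq\tfrac17\quad\text{in }\Omega(t_0).\]
This improves the assumption on $W(a_0,\cdot)$. By continuity, the
assumption holds for every $t_0$, and \eqref{eq:norad} follows. Finally,
\eqref{eq:osc} on the backward incoming characteristic gives
$|Z(a,t)|\leq\sup_{a'\geq a}|Z(a',0)|+Ca^{-1/4}$.
\end{proof}

\section{Rigidity of solutions without radiation}\label{sec:rigid}
We now know that every point with $a\geq a_0$ is small. Three scenarios
remain to be excluded. The solution could oscillate forever at bounded
distances, its energy could drift to longer and longer wavelengths, or
its energy could concentrate on a vanishing mass in the core. We treat
them in this order.

\subsection{Local decay of the wave energy}

\begin{proposition}\label{prop:rellich}
There is $a_1\geq a_0$ such that, for every $L>a_1$,
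\begin{equation}\label{eq:localdecay}
\lim_{T\to\infty}\frac1T\int_0^T\int_{a_1}^L\cE\,da\,dt=0.
\end{equation}
\end{proposition}
\begin{proof}
We have $4\nu|WZ|\leq2(W^2+Z^2)$. By \eqref{eq:B2}, we can thus fix
$a_1$ such that
\begin{equation}\label{eq:B2rough}
\cM_t+\cN_a\geq-\frac{9}{4a}\,\cN\quad\text{for }a\geq a_1.
\end{equation}
Take any sequence $T_j\to\infty$. For a function $F(a,t)$ that is bounded
uniformly in $t$ on bounded intervals of $a$, let $\langle F\rangle(a)$
be the weak-$*$ limit of $T_j^{-1}\int_0^{T_j}F\,dt$ in
$L^\infty_{loc}([a_1,\infty))$. We need only finitely many $F$, so these
limits exist along a subsequence. The operation is linear and monotone,
and hence it obeys the Cauchy-Schwarz inequality. When we apply it to a
balance law, the time derivative drops out. The resulting relations in
$a$ hold in the sense of distributions. Set
\[A=\langle a^{n-1}u^2\rangle,\quad B=\langle a^{n-1}q^2\rangle,\quad
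N=\langle\cN\rangle,\quad Y=\langle\xi q\rangle.\]
Then $2N=(1+o(1))(A+B)$, and $N$ is integrable by \eqref{eq:C0}. It is
enough to prove that $N=0$ almost everywhere. Suppose that this is false.

\textit{Step 1: a lower bound.} By \eqref{eq:B2rough}, $a^{9/4}N$ is
non-decreasing. So for some $c>0$ and all large $a$,
\begin{equation}\label{eq:lower}
N\geq ca^{-9/4}.
\end{equation}

\textit{Step 2: a monotone quantity.} By \eqref{eq:lower},
$a^{-5/2}=o(N)$. So \eqref{eq:B2} and \eqref{eq:B3} give
\[aN'\geq-\nu(A-B)+o(N),\qquad Y'=A-B+o(N).\]
Hence $\Psi:=2aN+(n-\frac32)Y$ satisfies, for large $a$,
\[\Psi'\geq\tfrac12A+\tfrac32B+o(N)\geq B.\]
By \eqref{eq:xi}, $|Y|\leq C\sqrt{aN}$. Since $N$ is integrable, the
essential lower limit of $aN$ at infinity is zero. So the non-decreasing
function $\Psi$ tends to zero, and for almost every large $a$,
\begin{equation}\label{eq:PsiIneq}
2aN(a)+\int_a^\infty B\,da'\leq\big(n-\tfrac32\big)|Y(a)|.
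\end{equation}

\textit{Step 3: Hardy's inequality.} We have
$\langle\xi^2\rangle'=2\langle\xi\xi_a\rangle$. By \eqref{eq:xieq},
\[\frac{d}{da}\sqrt{1+\langle\xi^2\rangle}\leq\langle\xi_a^2\rangle^{1/2}
\leq(1+o(1))a^\nu\sqrt B+\frac Ca.\]
Let $\eps=\frac1{100}$, and fix $R$ large. The constants in the rest of
the proof may depend on $R$. For $a\geq R$, we have
$2N\geq(1-\eps)(A+B)$ and
\begin{equation}\label{eq:Y}
|Y|\leq\langle q^2\rangle^{1/2}\langle\xi^2\rangle^{1/2}
\leq a^{-\nu}\sqrt B\Big(C\ln a+(1+\eps)\int_R^aa'^{\,\nu}\sqrt B\,da'\Big).
\end{equation}
Put $f=a^{5/8}\sqrt B$ and $\alpha=\nu-\frac58>-\frac12$. Let
$\|\cdot\|$ be the norm of $L^2(R,L)$. Hardy's inequality states that
\[\Big\|a^{-\alpha-1}\int_R^aa'^{\,\alpha}f\,da'\Big\|\leq\frac{\|f\|}{\alpha+\frac12}
=\frac{2}{n-\frac54}\,\|f\|.\]
Also, $a^{-\alpha-1}\ln a\in L^2(R,\infty)$. Multiply \eqref{eq:PsiIneq}
by $a^{1/4}$ and integrate over $(R,L)$. Using \eqref{eq:Y} on the right,
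and Fubini's theorem and $B\in L^1$ on the left, we get
\[(1-\eps)\int_R^La^{5/4}A\,da+\Big(1-\eps+\frac45\Big)\|f\|^2
\leq C+C\|f\|+(1+\eps)\frac{2n-3}{n-\frac54}\,\|f\|^2,\]
with $C$ independent of $L$. The last fraction is $\frac43$ for $n=2$
and $\frac{12}7$ for $n=3$, and we have
$(1+\eps)\frac{12}{7}<\frac95-\eps$. So $\int_R^La^{5/4}(A+B)\,da$ stays
bounded as $L\to\infty$. This contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Decay of the total wave energy}
Let
\[\Ew(t):=\int_{a_1}^\infty\cE(a,t)\,da\leq C_0.\]
In this subsection, $o_T(1)$ denotes a quantity that tends to zero as
$T\to\infty$. We first show that no wave of length comparable to $T$ is
present at time $T$.

\begin{lemma}\label{lem:blowdown}
We have $\displaystyle\frac1{T^2}\int_{a_1}^{3T}\xi(a,T)^2a^{1-n}\,da=o_T(1)$.
\end{lemma}
\begin{proof}
For $a\geq a_1/T$, set
\[\xi^T(a,t)=T^{-n/2}\xi(Ta,Tt),\qquad(u^T,q^T)(a,t)=T^{n/2}(u,q)(Ta,Tt).\]
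Then $|\xi^T|\leq Ca^{n/2}$, and $(u^T,q^T)$ is bounded in
$L^\infty_tL^2(a^{n-1}da)$. By \eqref{eq:xieq}, both first derivatives of
$\xi^T$ are bounded in $L^\infty_tL^2_{loc}(0,\infty)$. So any sequence
$T\to\infty$ has a subsequence along which $\xi^T\to\tilde\xi$ locally
uniformly and $(u^T,q^T)\rightharpoonup(\tilde u,\tilde q)$ weakly.
Passing to the limit in \eqref{eq:xieq}, we find
\[\tilde\xi_t=a^{n-1}\tilde u,\qquad\tilde\xi_a=-a^{n-1}\tilde q,\qquad
\tilde u_t+\tilde q_a=0\qquad\text{for }a,t>0.\]

Regard $a$ as the radial variable in $\R^n$. Then $\tilde q$ and the
radial field $\tilde\bu$ with profile $\tilde u$ belong to
$L^\infty_tL^2(\R^n)$. Away from the origin they solve
\[\tilde q_t+\div\tilde\bu=0,\qquad\tilde\bu_t+\grad\tilde q=0.\]
Since $n\geq2$, the origin can be cut off by functions whose gradients
tend to zero in $L^2$. So the system holds in all of $\R^n$, and the
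solution is an orbit of a strongly continuous unitary group on $L^2$. By
\eqref{eq:speed}, it vanishes for $a>t$. Letting $t\to0$, we see that its
initial value is zero. Thus $\tilde u=\tilde q=0$.

So $\tilde\xi$ is constant, and $|\tilde\xi|\leq Ca^{n/2}$ forces
$\tilde\xi=0$. The quantity in the lemma equals
$\int_{a_1/T}^3\xi^T(a,1)^2a^{1-n}da$, which tends to zero by dominated
convergence.
\end{proof}

\begin{proposition}\label{prop:total}
We have $\displaystyle G(T):=\frac1T\int_0^T\Ew(t)\,dt\to0$ as $T\to\infty$.
\end{proposition}
\begin{proof}
Add $a$ times \eqref{eq:B2} to $\nu$ times \eqref{eq:B3}. The terms with
$WZ$ cancel, and
\begin{equation}\label{eq:virial}
\big(a\cM+\nu\mu\theta^{-1}\xi u\big)_t+\big(a\cN+\nu\xi q\big)_a
\geq(1+o(1))\cE-Ca^{-5/2}.
\end{equation}
Both expressions in parentheses on the left are bounded by
$C(a\cE+\sqrt{a\cE})$.

Fix $L>a_1$. Let $\psi(a)$ be the piecewise linear cutoff that equals $1$
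on $[L+1,2T]$ and vanishes outside $[L,3T]$. Multiply \eqref{eq:virial}
by $\psi/T$, and integrate in $a$ and over $0\leq t\leq T$. The following
terms are $o_T(1)$:
\begin{itemize}
\item the term with $\psi'$ on $[L,L+1]$, by \eqref{eq:localdecay};
\item the term with $\psi'$ on $[2T,3T]$, by \eqref{eq:speed};
\item the boundary term at $t=0$, since $\cE(\cdot,0)$ is integrable;
\item the boundary term with $\xi u$ at $t=T$, by Lemma \ref{lem:blowdown}.
\end{itemize}
By \eqref{eq:localdecay} and \eqref{eq:speed} again,
$T^{-1}\iint\psi\cE=G(T)+o_T(1)$. The remaining errors on the right are
arbitrarily small if $L$ is large, uniformly in $T$. Finally,
$\cM\leq W^2+o(\cE)$, and $T^{-1}\int_{a_1}^{3T}a\,o(\cE)\,da=o_T(1)$.
We arrive at
\begin{equation}\label{eq:G}
G(T)\leq\int_{a_1}^{3T}\frac aT\,W(a,T)^2\,da+o_T(1).
\end{equation}

We now use the absence of radiation. Fix $\delta\in(0,\frac12)$. The
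ranges $a\leq\sqrt T$ and $a\geq(1+\delta)T$ contribute $o_T(1)$ to the
integral in \eqref{eq:G}. In between, $W^2\leq(1+o_T(1))\cE$ and
\[\frac aT\leq1-\delta+2\delta\,\mathbf 1_{\{|a-T|\leq\delta T\}}.\]
By \eqref{eq:norad}, $\int_{|a-T|\leq\delta T}W^2da\leq C\delta$. So
there is $C_2>0$, independent of $\delta$, such that for all large $T$,
\[G(T)\leq(1-\delta)\Ew(T)+C_2\delta^2=(1-\delta)\big(G(T)+TG'(T)\big)+C_2\delta^2.\]
If $G\geq2C_2\delta$ at one such $T$, then $TG'\geq C_2\delta^2$ from
then on. This is impossible, since $G\leq C_0$. Hence
$\limsup G\leq2C_2\delta$ for every $\delta$.
\end{proof}

\begin{corollary}\label{cor:times}
There are times $t_j\to\infty$ such that $\Ew(t_j)\to0$, and
$(u,q)(a_1,t_j+t)\to0$ locally uniformly in $t\in\R$.
\end{corollary}
\begin{proof}
By \eqref{eq:B1}, $\Ew'=\cQ(a_1,t)$ is bounded. So Proposition
\ref{prop:total} yields times $t_j\geq j$ such that
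$\eta_j:=\sup_{|t-t_j|\leq j}\Ew(t)\to0$.

Fix $\tau$ and $L>a_1$, and let $|t-t_j|\leq\tau$. From $(a_1,t)$, follow
the outgoing characteristic forward and the incoming one backward, until
they reach $a=L$. This takes a time at most $2L$. For $j\geq\tau+2L$,
Lemma \ref{lem:arc} and \eqref{eq:a0} give
\[(|W|+|Z|)(a_1,t)\leq C\eta_j^{1/2}+C\sup_{t'\geq0}(|W|+|Z|)(L,t').\]
Let $j\to\infty$ and then $L\to\infty$, and use Theorem \ref{thm:norad}.
\end{proof}

\subsection{The core}
We have no pointwise bounds so far for $a<a_0$. We obtain them near the
times $t_j$ by using the label as the evolution variable.

Let $m_1=a_1^n/n$. Along a subsequence, $y(m_1,t_j)$ converges to some
$y_1$. Since $y_t=r^{n-1}u$, Corollary \ref{cor:times} gives
\begin{equation}\label{eq:trace}
(y,u,p)(m_1,t_j+t)\to\big(y_1,0,P(m_1,y_1)\big)\quad\text{locally uniformly in }t.
\end{equation}
Let $(\bar y,\bar p)$ solve \eqref{eq:steady} with value
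$(y_1,P(m_1,y_1))$ at $m_1$. By Lemma \ref{lem:P}, it exists for all
$m\geq m_1$. Let $(m_*,\infty)$ be the largest subinterval of
$(0,\infty)$ on which it exists with $\bar y,\bar p>0$. Both functions
are non-decreasing, so they have non-negative limits at $m_*$.

\begin{lemma}\label{lem:sideways}
As $j\to\infty$, $(y,u,p)(m,t_j+t)\to(\bar y(m),0,\bar p(m))$ locally
uniformly for $(m,t)\in(m_*,m_1]\times\R$. Moreover,
$\bar y\bar p\to0$ as $m\to m_*$.
\end{lemma}
\begin{proof}
Take $m_2\in[m_*,m_1)$ such that $\bar y$ and $\bar p$ have positive
lower bounds on $(m_2,m_1]$. Set
\[R_\pm=U\pm\int_{\bar p}^pk(p')\,dp',\qquad\Lambda=\frac{r^{n-1}}{k\sqrt\mu},
\qquad\Delta=|R_+|+|R_-|+|y-\bar y|.\]
From \eqref{eq:lag} and \eqref{eq:steady}, we have
$\pa_m(y-\bar y)=J(p)-J(\bar p)$ and
\[\big(\pa_m\pm\Lambda^{-1}\pa_t\big)R_\pm
=\pm h\Big(\frac{k(p)}{y^2}-\frac{k(\bar p)}{\bar y^2}\Big)
+\Big(\frac{\mu_m}{2\mu}-\frac{(n-1)J}{ny}\Big)U.\]
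There are $\eps_0,K>0$, depending on $m_2$, with the following property.
Wherever $m\in(m_2,m_1]$ and $\Delta\leq\eps_0$, we have
$\Lambda^{-1}<K$, and the three right hand sides are bounded by
$K(1+|\mu_m|)\Delta$.

Fix $\tau>0$, and for large $j$ define the continuous function
\[D_j(m)=\sup\big\{\Delta(m,t):|t-t_j|\leq\tau+K(m-m_2)\big\}.\]
Suppose $D_j\leq\eps_0$ on $[m,m_1]$. The curves
$dt/dm=\pm\Lambda^{-1}$ and $t=\mathrm{const}$, followed from level $m$
up to level $m_1$, stay in the trapezoid that appears in the definition
of $D_j$. Hence
\[D_j(m)\leq3D_j(m_1)+3K\int_m^{m_1}(1+|\mu_m|)D_j\,dm'.\]
Now $\mu_m\in L^1(0,m_1)$, and $D_j(m_1)\to0$ by \eqref{eq:trace}.
Gr\"onwall's inequality and continuity show that $D_j\to0$ uniformly on
$(m_2,m_1]$. This proves the first claim.

Suppose both $\bar y$ and $\bar p$ have positive limits at $m_*$. Then
$m_*=0$ by maximality, and we may take $m_2=0$ above. So
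$y(\cdot,t_j)\to\bar y$ uniformly on $(0,m_1]$. This contradicts
$y(0,t_j)=0$.
\end{proof}

The limiting flow might be a hollow vortex, with $\bar y>0$ and
$\bar p=0$ at $m_*$. The next estimate allows for this.

\begin{lemma}\label{lem:core}
We have $m_*=0$. For $0<m<m_1$, with $C$ depending only on $n$ and $\gamma$,
\begin{equation}\label{eq:Eupper}
E\leq C\bar y(m)\bar p(m)+p_*\bar y(m)
+\int_m^\infty\Big(\frac h{\bar y}+e(J(\bar p))\Big)\,dm'.
\end{equation}
\end{lemma}
\begin{proof}
Fix $m\in(m_*,m_1)$, and consider
\[I_m(t)=\int_0^m\Big(\frac{\mu u^2}{2}+\frac hy+\frac{pJ}{\gamma-1}\Big)\,dm'.\]
By \eqref{eq:lag}, $I_m'=-r^{n-1}up$, evaluated at $m$. So
$I_m(t_j+t)-I_m(t_j)\to0$ locally uniformly in $t$, by Lemma
\ref{lem:sideways}. We also have the virial identity
\[\frac{d}{dt}\int_0^m\mu ru\,dm'=\int_0^m\Big(\mu u^2+\frac{nh}{y}+npJ\Big)dm'-n\,(yp)(m,t).\]
The integral on the right is at least $\min\{2,n(\gamma-1)\}I_m$. The
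integral on the left is bounded in time, by \eqref{eq:energy} and the
bound on $\xi$. Average over $|t-t_j|\leq\tau$, let $j\to\infty$, and
then let $\tau\to\infty$. We obtain
\begin{equation}\label{eq:coreenergy}
\limsup_{j\to\infty}I_m(t_j)\leq C\bar y(m)\bar p(m).
\end{equation}

By Jensen's inequality,
$\gamma\int_0^mpJ\,dm'=\int_0^mJ^{1-\gamma}dm'\geq m^\gamma y^{1-\gamma}$.
So \eqref{eq:coreenergy} implies
$m^\gamma y_1^{1-\gamma}\leq C\bar y(m)\bar p(m)$. Letting $m\to m_*$ and
using Lemma \ref{lem:sideways}, we find $m_*=0$.

Now evaluate \eqref{eq:energy} at $t=t_j$. By \eqref{eq:e}, the integral
over $(0,m)$ is at most $I_m(t_j)+p_*y(m,t_j)$. On $(m,m_1)$, the
integrand converges uniformly to the one in \eqref{eq:Eupper}.

On $(m_1,\infty)$, both $u(\cdot,t_j)$ and $q(\cdot,t_j)$ tend to zero in
$L^2(dm)$, since $\Ew(t_j)\to0$. There we have
\[y_m=J(P(m,y)+q),\qquad\bar y_m=J(P(m,\bar y)).\]
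So $y(\cdot,t_j)\to\bar y$ locally uniformly, by Gr\"onwall's inequality.
We have $h/y\leq Ch/m$ and $|P-p_*|\leq C/m$. By dominated convergence,
$h/y\to h/\bar y$ in $L^1(dm)$ and $p-p_*\to\bar p-p_*$ in $L^2(dm)$.
Since $p$ stays close to $p_*$, and $e(J(p))$ vanishes to second order at
$p_*$, the integral of $e$ converges too. Together with
\eqref{eq:coreenergy}, this proves \eqref{eq:Eupper}.
\end{proof}

It remains to observe that the potential energy is convex in $y$, so that
the limiting steady flow minimizes it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If \eqref{eq:threshold} holds for all $r>0$, then the data form a
time-independent solution, and the first claim follows by uniqueness.

Conversely, assume $T_*=\infty$, and fix any $t\geq0$. The functions
$1/y$ and $e(J)$ are convex. By \eqref{eq:steady}, we have at time $t$
\begin{align*}
\frac hy+e(J)-\frac h{\bar y}-e(J(\bar p))
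&\geq-\frac{h}{\bar y^2}(y-\bar y)+(p_*-\bar p)\big(J-J(\bar p)\big)\\
&=\pa_m\big[(p_*-\bar p)(y-\bar y)\big].
\end{align*}
As $m\to\infty$, we have $p_*-\bar p=O(m^{-1})$, $\bar y-m=O(\ln m)$ and
$y-m=O(\sqrt m)$. So the bracket tends to zero. Integrate over
$(m,\infty)$, and use \eqref{eq:Eupper} and $0<\bar p\leq p_*$. We get
\[\int_m^\infty\Big(\frac hy+e(J)\Big)\,dm'\geq E-(C+1)\bar y(m)\bar p(m)-p_*y(m,t).\]
As $m\to0$, the right hand side tends to $E$, by Lemmas
\ref{lem:sideways} and \ref{lem:core}. Comparing with
\eqref{eq:energy}, we conclude that $u(\cdot,t)\equiv0$.

Since $t$ is arbitrary, $u_t\equiv0$ as well. The last equation in
\eqref{eq:lag} then reads $p_m=h/y^2$, that is, $\pa_rp=\rho v^2/r$. At
$t=0$, this is \eqref{eq:threshold}. So $T_*<\infty$ whenever
\eqref{eq:threshold} fails, and \eqref{eq:BKM} follows from Theorem
\ref{thm:local}.
\end{proof}

\section{Further discussion}\label{sec:discussion}
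Theorem \ref{thm:main} identifies the subcritical region for radially
symmetric gas dynamics around a non-vacuous state in dimensions two and
three. It consists of the equilibria alone. This differs from the
pressure-less systems with forces in \cite{Tan}, for which many
time-dependent flows are globally regular.

Several questions remain.
\begin{enumerate}
\item \textit{The time and the type of the singularity.}
Our proof is by contradiction. It gives no upper bound on $T_*$, and it
does not say what the first singularity is. Both shocks \cite{CM} and
implosions \cite{MRRS} are known to occur.
\item \textit{Pressure together with forces.}
With a repulsive Poisson force and a charged background, small
irrotational data are global in 3D \cite{Guo}. So the analogue of
Theorem \ref{thm:main} is false for that system, and our method does not
determine its threshold.
\item \textit{Flows without symmetry.}
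Radial symmetry is used in an essential way in Lemmas \ref{lem:arc} and
\ref{lem:sideways}, where the solution is controlled along individual
characteristics. We do not know whether every non-constant isentropic
and irrotational $H^s$ flow in two or three dimensions blows up in finite
time.
\item \textit{Entropy solutions.}
The proof suggests that, after the singularity, shocks dissipate all of
the acoustic energy of a radial flow as $t\to\infty$. A proof would
require versions of the same two lemmas for weak solutions.
\end{enumerate}

\end{document}
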